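# On the local times of an arbitrary semimartingale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a special semimartingale, with no restriction on its jumps. The predictable part of $|X-a|$ is shown to be a Hölder-continuous function of the level $a$. This extends Trotter's theorem, and it implies that every semimartingale has local times which are bounded and right upper semicontinuous in $a$. The Barlow–Yor inequalities are extended to all local martingales; in particular, $M$ belongs to $H^1$ if and only if the supremum over $a$ of the compensator of $|M-a|$ is integrable. The sets of levels at which a purely discontinuous semimartingale can have local time are determined exactly, for each degree of summability of the jumps, as are the possible mean local times of a martingale with given terminal law.

**Résumé.** Soit $X$ une semimartingale spéciale, sans restriction sur ses sauts. On montre que la partie prévisible de $|X-a|$ est une fonction höldérienne du niveau $a$. Ceci étend le théorème de Trotter et entraîne que toute semimartingale admet des temps locaux bornés et semi-continus supérieurement à droite en $a$. Les inégalités de Barlow–Yor sont étendues à toutes les martingales locales. On détermine les ensembles de niveaux où une semimartingale purement discontinue peut avoir un temps local non nul, ainsi que les temps locaux moyens possibles d'une martingale de loi terminale donnée.

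## 0. Introduction

The local time of a semimartingale $X$ at the level $a$ is the continuous, increasing process $L^a$ which appears in Meyer's form [14] of the Tanaka formula,

$$|X_t-a|=|X_0-a|+\int_0^t\operatorname{sgn}(X_{s-}-a)\,\mathrm dX_s+L^a_t+J^a_t,\tag{1}$$

where $J^a_t$ is the sum of $2|X_s-a|$ over those times $s\le t$ at which $X$ jumps across $a$. Two classical results govern its dependence on $a$. The first is Trotter's theorem [20], that Brownian local time is jointly continuous, together with its extension by Yor [21]: $L^a$ may be taken càdlàg in $a$ whenever the jumps of $X$ are locally summable (Hypothesis A of [15]; see Theorem IV.56 there). The second is the theorem of Barlow and Yor [1, 2]: if $M$ is a continuous local martingale with $M_0=0$ then $\sup_aL^a_\infty$ and $M^*:=\sup_t|M_t|$ have equivalent $L^p$ norms.

Hypothesis A cannot simply be dropped. Azéma's martingale has local time at one level only ([15], Section IV.6), and Belton [4] found the same behaviour in the monotone Poisson process, from which he deduced that its jumps are not summable. Such examples raise two questions: what regularity do local times have in general, and how large can the set of anomalous levels be?

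Little seems to be known about either. There is always a measurable version [19], and Łochowski, Obłój, Prömel and Siorpaes [11] have developed a pathwise theory in the spaces $L^p(\mathrm da)$, but neither controls the behaviour on a null set of levels, which is where these examples have all their local time. Chao and Chou [6] obtained local-time inequalities for the Azéma martingales. (Densities of occupation time, such as those studied by Bass [3], are different objects.)

Both questions are answered here, for all semimartingales. Let $K^a$ be the compensator of $J^a$ and call $\Lambda^a:=L^a+K^a$ the *predictable local time*; for a local martingale $M$ this is the compensator of $|M-a|$. Section 1 collects some standard estimates. In Section 2 it is proved that Trotter's theorem holds for $\Lambda$: by Theorem 2.3, the predictable local time of every local martingale satisfies

$$|\Lambda^a_t-\Lambda^b_t|=O\Bigl(\sqrt{|a-b|\log(1/|a-b|)}\Bigr),$$

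locally uniformly in the levels and in time, and there is a corresponding statement for special semimartingales. The irregularity of $L^a$ thus comes from the way in which a regular quantity is shared between $L^a$ and $K^a$. It follows in Section 3 that the local times of any semimartingale may be defined at all levels simultaneously, so as to be bounded and right upper semicontinuous.

Section 4 extends the Barlow–Yor inequalities. By Theorem 4.2, every local martingale with $M_0=0$ satisfies

$$\tfrac14\,\mathbb E[M^*]\le\mathbb E\Bigl[\sup_a\Lambda^a_\infty\Bigr]\le C\,\mathbb E[M^*],$$

which appears to be new even in discrete time. Furthermore, $M^*$ is equivalent in $L^p$, for $1\le p<\infty$, to the supremum of a natural density of the whole quadratic variation $[M]$.

The anomalous levels are described in Sections 5 and 6. Let $1<p\le2$ and consider the purely discontinuous semimartingales for which $\sum_{s\le t}|\Delta X_s|^p$ is finite. By Theorems 5.3 and 6.3, a set of levels is the set where such a process has non-zero local time if and only if it is a countable union of bounded, right-closed null sets, each having gaps $G$ such that

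$$\sum_G|G|^{p-1}<\infty.$$

The result holds for a general gauge, and it shows that Hypothesis A cannot be weakened in Yor's theorem. Theorem 6.2 characterises the functions $a\mapsto\mathbb E[L^a_\infty]$. Section 7 returns to the monotone Poisson process, and the appendices give the sharp modulus of continuity and an invariance principle.

The plan of the proof of Theorem 2.3, in which an exponential inequality is applied to the Tanaka formula along dyadic levels, goes back to McKean [13]. The new points are that this plan survives arbitrary jumps once $J^a$ is compensated, and that it can be carried out on averages, so that no a priori bound is needed. Compensated Tanaka formulae for symmetric Lévy processes may be found in [17].

### 0.1. Conventions

Filtrations satisfy the usual conditions, and semimartingales are real valued and càdlàg. If $X=X_0+M+V$ is the canonical decomposition of a special semimartingale then $M$ is its *martingale part* and $V$ its *predictable part*. A semimartingale is *purely discontinuous* if $[X]^c=0$. The letter $C$ denotes a universal constant, which may change from line to line.

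Three facts from [15], Section IV.5, are used freely: the Meyer–Itô formula for differences of convex functions, the occupation formula $\int\varphi(a)L^a_t\,\mathrm da=\int_0^t\varphi(X_{s-})\,\mathrm d[X]^c_s$, and the fact that $\mathrm dL^a$ is carried by $\{t:X_{t-}=X_t=a\}$.

### 0.2. Notation

Let $\operatorname{sgn}(x):=\mathbb 1_{x>0}-\mathbb 1_{x\le0}$ and $X^*:=\sup_t|X_t-X_0|$, and let $|V|$ be the variation process of $V$. If $Z^a$ is a quantity which depends on the level $a$ then $Z^I:=|I|^{-1}\int_IZ^a\,\mathrm da$ is its average over the interval $I$. For an increasing process $Z^a$, let $Z^\sharp:=\sup_aZ^a_\infty$.

For a jump from $x$ to $y$, of size $\rho:=|y-x|$, let

$$k^a(x,y):=2|y-a|\,\mathbb 1_{x\wedge y\le a<x\vee y}\qquad\text{and}\qquad q^a(x,y):=4\bigl(|x-a|\wedge|y-a|\bigr)\mathbb 1_{x\wedge y\le a<x\vee y}.$$

As functions of $a$, both have integral $\rho^2$ and are bounded by $2\rho$; the first is right continuous, the second is $4$-Lipschitz, and $q^a\le2k^a$. Then

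$$J^a_t=\sum_{0<s\le t}k^a(X_{s-},X_s),\qquad Q^a_t:=\sum_{0<s\le t}q^a(X_{s-},X_s),\qquad D^a_t:=L^a_t+Q^a_t,$$

so that $\int D^a_t\,\mathrm da=[X]_t$.

A function $f$ is *right upper semicontinuous* if $\limsup_{b\downarrow a}f(b)\le f(a)$ for all $a$. A set is *right closed* if it contains the limit of each of its bounded, decreasing sequences. The *gaps* of a set $F\subseteq\mathbb R$ are the bounded components of $\mathbb R\setminus\overline F$.

## 1. Some martingale estimates

**Lemma 1.1 ([9], Lemma 26.19).** *Let $N$ be a local martingale with $N_0=0$ and $|\Delta N|\le c$, and let $g(x):=(\mathrm e^x-1-x)/x^2$. If $\theta>0$ then $\exp(\theta N-\theta^2g(\theta c)\langle N\rangle)$ is a supermartingale. Consequently,*

$$\mathbb P\bigl(|N_t|>\theta g(\theta c)\langle N\rangle_t+v/\theta\text{ for some }t\bigr)\le2\mathrm e^{-v}\qquad\forall v\ge0.$$

Note that $g<1$ on $]0,1]$ and $g(0+)=1/2$.

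**Lemma 1.2.** *A semimartingale $Z$ with $|\Delta Z|\le c$ is special, its martingale part $N$ satisfies $|\Delta N|\le2c$, and $\langle N\rangle$ is at most the compensator of $[Z]$.*

**Proof.** The first two claims are [8], Lemma I.4.24. If $A$ is the predictable part then $[Z]=[N]+2[N,A]+[A]$, and $[N,A]$ is a local martingale by [8], Proposition I.4.49. □

**Lemma 1.3 (Garsia–Neveu; [7], VI.99).** *Let $A$ be an adapted, right-continuous, increasing process with $A_0=0$, and let $\zeta\ge0$ be a random variable. Suppose that*

$$\mathbb E[A_\infty-A_{T-}|\mathcal F_T]\le\mathbb E[\zeta|\mathcal F_T]$$

*for every stopping time $T$, or that $A$ is predictable and the same holds with $A_T$ in place of $A_{T-}$. Then $\|A_\infty\|_p\le p\|\zeta\|_p$ for $1\le p<\infty$.*

**Remark 1.4.** Let $X$ be special, let $S\le T$ be stopping times and let $A\in\mathcal F_S$ be a non-null subset of $\{S<\infty\}$. Then $t\mapsto X_{(S+t)\wedge T}$ is special for $\mathbb P(\cdot|A)$ and $(\mathcal F_{S+t})_{t\ge0}$; compare [4], Lemma 1.2. Its martingale part, predictable part, jump compensator and local times are the increments of those of $X$ between $S$ and $(S+t)\wedge T$.

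## 2. The predictable local time

**Definition 2.1.** Let $X=X_0+M+V$ be special. Let $\nu$ be the compensator of the random measure $\sum_{s:\Delta X_s\ne0}\delta_{(s,X_{s-},X_s)}$ on $\mathbb R_+\times\mathbb R^2$, and let $\nu_t:=\nu(]0,t]\times\cdot)$. By [8], II.1.17 and II.2.29, it may be assumed that $\nu$ is carried by $\{x=X_{s-}\}$ and that

$$\nu(\{t\}\times\mathbb R^2)\le1\qquad\text{and}\qquad\int\rho\wedge\rho^2\,\mathrm d\nu_t<\infty\qquad\forall t\ge0.\tag{2}$$

The process $J^a$ is locally integrable, since $\Delta J^a\le2|\Delta X|$, and its compensator is $K^a_t:=\int k^a\,\mathrm d\nu_t$. The *predictable local time* of $X$ is $\Lambda^a:=L^a+K^a$.

Let $\psi^a(x):=|x-a|$. By (1), the predictable part of $\psi^a(X)$ is

$$\Gamma^a_t:=\Lambda^a_t+\int_0^t\operatorname{sgn}(X_{s-}-a)\,\mathrm dV_s.\tag{3}$$

Similarly, by the Meyer–Itô formula, the predictable part of $\psi^I(X)$ is $\Gamma^I$, where the averages are formed from a measurable version of $L$. Note that $\Gamma^I+|V|$ is increasing and dominates $\Lambda^I$.

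**Lemma 2.2.** *Let $I$ be a compact interval. Let $f$ be a difference of convex functions which is $2$-Lipschitz and constant on each component of $\mathbb R\setminus I$. Then the martingale part $N$ of $f(X)$ satisfies $\langle N\rangle\le4|I|\Lambda^I$.*

**Proof.** If the segment between $x$ and $y$ meets $I$ in an interval of length $l$ then

$$(f(y)-f(x))^2\le4l^2\le4\int_Ik^a(x,y)\,\mathrm da.$$

Furthermore, $[f(X)]^c=\int f'(X_{s-})^2\,\mathrm d[X]^c_s\le4|I|L^I$. Hence $[f(X)]\le4|I|(L^I+J^I)$, and Lemma 1.2 applies. □

**Theorem 2.3.** *If $X$ is a special semimartingale then the processes $\Gamma^a$ may be chosen so that $a\mapsto\Gamma^a_t$ is continuous, uniformly for $t$ in bounded intervals; let $\Lambda^a$ then be given by* (3). *For every compact interval $I_0$, of length $\lambda>0$, there is a random variable $\xi\ge0$ with $\mathbb P(\xi>v)\le12\mathrm e^{-v}$ and the following property. If*

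$$R_t:=\Lambda^{I_0}_t+|V|_t+\lambda(1+\xi)$$

*then, almost surely, for all $t\ge0$ and all distinct $a,b\in I_0$,*

$$|\Gamma^a_t-\Gamma^b_t|\le C\sqrt{r\log(\mathrm e/r)}\,R_t,\qquad\text{where }r:=|a-b|/\lambda,\tag{4}$$

*and*

$$\Lambda^a_t\le CR_t,\qquad Q^a_t\le2J^{I_0}_t+CR_t.\tag{5}$$

**Proof.** Let $\mathcal D_n$ be the partition of $I_0$ into $2^n$ intervals, closed on the left, of length $r_n:=\lambda2^{-n}$. Let $\delta_n:=\sqrt{n2^{-n}}$, so that $\delta_n<1$ and $r_n/\delta_n=\lambda\delta_n/n$.

Let $n\ge1$ and let $I,I'\in\mathcal D_n$ be adjacent. The function $f:=\psi^I-\psi^{I'}$ satisfies $|f|\le r_n$, and Lemma 2.2 applies to it on the closure of $I\cup I'$. Thus

$$\Gamma^I-\Gamma^{I'}=f(X)-f(X_0)-N,\qquad|\Delta N|\le4r_n,\qquad\langle N\rangle\le4r_n(\Lambda^I+\Lambda^{I'}),$$

where $N$ is a local martingale. Next, $|q^I-q^{I'}|$ is at most $4r_n$ and at most $2(k^I+k^{I'})$. If $\widetilde Q^I_t:=Q^I_t-\int q^I\,\mathrm d\nu_t$ and $N':=\widetilde Q^I-\widetilde Q^{I'}$ then Lemma 1.2 gives

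$$|\Delta N'|\le8r_n,\qquad\langle N'\rangle\le8r_n(\Lambda^I+\Lambda^{I'}).$$

Let $\theta_n:=\delta_n/(8r_n)$, and let $\xi$ be the least $v\ge0$ such that

$$|Z_t|\le\theta_n\langle Z\rangle_t+(n+v)/\theta_n\qquad\forall t\ge0$$

for all $n\ge1$ and each of the local martingales $Z=N$ and $Z=N'$ arising from $\mathcal D_n$. There are fewer than $2^{n+1}$ of these for each $n$, so Lemma 1.1 implies that

$$\mathbb P(\xi>v)\le\sum_{n\ge1}2^{n+2}\mathrm e^{-n-v}\le12\mathrm e^{-v}.$$

Fix $t\ge0$ and let

$$w_n:=\max_{I\in\mathcal D_n}\Gamma^I_t+|V|_t+10\lambda(1+\xi).$$

Since $(n+\xi)/\theta_n\le8\lambda\delta_n(1+\xi)$ and $2r_n\le2\lambda\delta_n$, the previous estimates show that

$$|\Gamma^I_t-\Gamma^{I'}_t|\le\delta_nw_n\qquad\text{and}\qquad|\widetilde Q^I_t-\widetilde Q^{I'}_t|\le2\delta_nw_n\tag{6}$$

whenever $I,I'\in\mathcal D_n$ are adjacent. The average over an element of $\mathcal D_{n-1}$ is the mean of the averages over its two halves, so $w_n\le w_{n-1}+\frac12\delta_nw_n$. As $\sum\delta_n<\infty$, it follows that

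$$w_n\le w_0\prod_{m\ge1}(1-\delta_m/2)^{-1}\le CR_t\qquad\forall n\ge0.\tag{7}$$

Let $I_n(a)$ be the element of $\mathcal D_n$ which contains $a$. By (6) and (7), $\Gamma^{I_n(a)}_t$ converges to a limit $\widetilde\Gamma^a_t$, and

$$|\widetilde\Gamma^a_t-\Gamma^{I_n(a)}_t|\le CR_t\sum_{m>n}\delta_m\le C\delta_nR_t\qquad\forall n\ge1.\tag{8}$$

If $|a-b|\le r_n$, or if $n=1$, then $I_n(a)$ and $I_n(b)$ are equal or adjacent. Hence (4) holds for $\widetilde\Gamma$.

To identify the limit, fix $a$. The process $\widetilde\Gamma^a$ is predictable and càdlàg, and it has finite variation because $\widetilde\Gamma^a+|V|$ is increasing. The martingale parts $N^n$ of $(\psi^{I_n(a)}-\psi^{I_0})(X)$ have jumps bounded by $4\lambda$, and they converge uniformly on bounded time intervals. Stopping when $\sup_n|N^n|$ first exceeds a constant shows that their limit is a local martingale. Thus $\widetilde\Gamma^a$ is the predictable part of $|X-a|$, and so is a version of $\Gamma^a$. The versions obtained from different intervals $I_0$ agree, by continuity.

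The first inequality in (5) follows from (7), as $\Lambda^a\le\Gamma^a+|V|$. For the second, (6) and (7) give $\widetilde Q^I_t\le\widetilde Q^{I_0}_t+CR_t$ for every $I\in\mathcal D_n$, whence

$$Q^I_t\le\widetilde Q^I_t+2K^I_t\le2J^{I_0}_t+CR_t.$$

Finally, $Q^a_t\le\liminf_nQ^{I_n(a)}_t$ by Fatou's lemma. □

**Remark 2.4.** This version of $\Lambda$ is used from now on. By (3) it is càdlàg in $a$, uniformly for $t$ in bounded intervals, and so it is increasing in $t$ for all $a$ simultaneously. If $X$ is a local martingale then $\Lambda=\Gamma$ is continuous in $a$; if $X$ is also quasi-left continuous then $\Lambda$ is jointly continuous. Compensation is essential, since a single jump from $x$ can make $a\mapsto L^a+J^a$ discontinuous at $x$.

## 3. Meyer's local time

**Theorem 3.1.** *Every semimartingale $X$ has a jointly measurable version of its local times such that, almost surely:*

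(i) *for all $a$, the function $t\mapsto L^a_t$ is continuous and increasing, and $\mathrm dL^a$ is carried by $\{t:X_{t-}=X_t=a\}$;*

(ii) *for all $s\le t$, the function $a\mapsto L^a_t-L^a_s$ is right upper semicontinuous;*

(iii) *for all $t$, the function $a\mapsto L^a_t$ is bounded and has compact support.*

*If $X$ is special then $L^a_t=\Lambda^a_t-K^a_t$ is such a version.*

**Proof.** There is an equivalent probability measure for which $\sup_{s\le n}|X_s-X_0|$ is integrable for every $n$, and local times are unaffected by the change. Hence $X$ may be assumed to be special.

Define $L^a:=\Lambda^a-K^a$ for all $a$. Outside one null set, this is Meyer's local time at every rational level. If $s\le t$ and $b\downarrow a$ through the rationals then, by Fatou's lemma,

$$\int_{]s,t]\times\mathbb R^2}k^a\,\mathrm d\nu\le\liminf_{b\downarrow a}(K^b_t-K^b_s)\le\Lambda^a_t-\Lambda^a_s.$$

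Thus $K^a$ is finite and $L^a$ is increasing. The first inequality holds equally for real $b\downarrow a$, which gives (ii).

If $b$ is rational then $\Delta\Lambda^b_t=\int k^b\,\nu(\{t\}\times\mathrm d(x,y))$ for all $t$. By (2), the bound $k^b\le2\rho$ and Remark 2.4, this identity persists as $b\downarrow a$. Hence $L^a$ is continuous.

Suppose that $X$ stays at distance at least $2\varepsilon$ from $a$ on $[s,t]$. Then $\Lambda^b_t-\Lambda^b_s=K^b_t-K^b_s$ for all rational $b\in\,]a,a+\varepsilon[$. On this time interval $k^b\le2\rho\mathbb 1_{\rho\ge\varepsilon}$, $\nu$-almost everywhere, so dominated convergence shows that $L^a_t=L^a_s$. Therefore $\mathrm dL^a$ is carried by the set where $X_{t-}=a$ or $X_t=a$, and the jump times may be discarded because they are countable. This proves (i), and (iii) follows from (i) and (5). □

This version of $L$ is used from now on.

## 4. The Barlow–Yor inequalities

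**Theorem 4.1.** *If $X=X_0+M+V$ is a special semimartingale and $1\le p<\infty$ then*

$$\|\Lambda^\sharp\|_p+\|Q^\sharp\|_p\le Cp\,\bigl\|X^*+|V|_\infty\bigr\|_p.$$

*The same bound therefore holds for $L^\sharp\le\Lambda^\sharp$ and for $D^\sharp\le\Lambda^\sharp+Q^\sharp$.*

**Proof.** Assume that the right-hand side is finite, so that $M\in H^1$, and first let $p=1$. Fix $\varepsilon>0$. After conditioning on the integer part of $X_0/\varepsilon$ and translating, it may be assumed that $|X_0|\le\varepsilon$. Let $T_0:=0$ and, for $j\ge1$, let

$$T_j:=\inf\{t:|X_t|>2^j\varepsilon\},\qquad I_j:=[-2^{j+1}\varepsilon,2^{j+1}\varepsilon],\qquad\pi_j:=|I_j|\,\mathbb P(T_{j-1}<\infty).$$

Then $\sum_j\pi_j\le C(\varepsilon+\mathbb E[X^*])$. Write $\nabla_jZ:=Z_{T_j}-Z_{T_{j-1}}$.

On $]T_{j-1},T_j]$ the process $X_-$ lies in the interior of $I_j$. If $a\notin I_j$ and $b$ is the nearer endpoint of $I_j$ then $\nabla_jL^a=0$, and $k^a(X_-,\cdot)\le k^b(X_-,\cdot)$ on this time interval. Hence

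$$\nabla_j\Lambda^a\le\nabla_j\Lambda^b\qquad\text{and}\qquad\nabla_jQ^a\le2\nabla_jJ^b.$$

For the levels in $I_j$, apply (5) to the process described in Remark 1.4, with $S=T_{j-1}$ and $T=T_j$. Since the increments of $J$ and $K$ have the same means, it follows that

$$\mathbb E\Bigl[\sup_a\nabla_j\Lambda^a+\sup_a\nabla_jQ^a\Bigr]\le C\,\mathbb E\bigl[\nabla_j\Lambda^{I_j}+\nabla_j|V|\bigr]+C\pi_j.$$

The Meyer–Itô formula and the inequalities $|x|\le\psi^{I_j}(x)\le|x|+|I_j|$ give

$$\mathbb E[\nabla_j\Lambda^{I_j}]\le\mathbb E\bigl[\nabla_j\psi^{I_j}(X)+\nabla_j|V|\bigr]\le\mathbb E\bigl[|X_{T_j}|-|X_{T_{j-1}}|+\nabla_j|V|\bigr]+\pi_j.$$

Summing over $j$ and letting $\varepsilon\to0$ proves the case $p=1$.

By Remark 1.4, this case implies that

$$\mathbb E\Bigl[\sup_a(\Lambda^a_\infty-\Lambda^a_T)+\sup_a(Q^a_\infty-Q^a_T)\Bigm|\mathcal F_T\Bigr]\le C\,\mathbb E\bigl[X^*+|V|_\infty\bigm|\mathcal F_T\bigr]$$

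for every stopping time $T$. Let $F$ be a finite set of levels. Lemma 1.3 now applies to the predictable process $\max_{a\in F}\Lambda^a$, and also to $\max_{a\in F}Q^a$, whose jumps are at most $4X^*$. As $\Lambda^a_t$ is right continuous and $Q^a_t$ is lower semicontinuous in $a$, the result follows by letting $F$ increase to $\mathbb Q$. □

**Theorem 4.2.** *If $M$ is a local martingale with $M_0=0$ then*

$$\tfrac14\,\mathbb E[M^*]\le\mathbb E[\Lambda^\sharp]\le C\,\mathbb E[M^*].\tag{9}$$

*If $1\le p<\infty$ then the three quantities*

$$\|M^*\|_p,\qquad\|D^\sharp\|_p\qquad\text{and}\qquad\|\Lambda^\sharp\|_p+\Bigl\|\sup_t|\Delta M_t|\Bigr\|_p$$

*are equivalent, with constants which depend only on $p$.*

**Proof.** By Theorem 4.1, only the upper bounds for $M^*$ need proof.

Suppose that $\Lambda^\sharp$ is integrable, fix $\varepsilon>0$ and let $A$ be the right-continuous modification of $t\mapsto\varepsilon+\sup_a\Lambda^a_t$. Let $S_0:=0$ and

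$$S_{i+1}:=\inf\{t>S_i:|M_t-M_{S_i}|>2A_t\},$$

so that $S_i\to\infty$. Let

$$m_i:=\mathbb E\bigl[|M_{S_{i+1}}-M_{S_i}|;S_{i+1}<\infty\bigr]\qquad\text{and}\qquad e_i:=\mathbb E[A_\infty;S_i<\infty=S_{i+1}].$$

If $B\in\mathcal F_{S_i}$ is contained in $\{S_i<\infty,\ |M_{S_i}-a|\le\eta\}$ then localisation and Fatou's lemma give

$$\mathbb E\bigl[|M_{S_{i+1}}-a|;B\cap\{S_{i+1}<\infty\}\bigr]\le\eta\,\mathbb P(B)+\mathbb E[A_{S_{i+1}};B],$$

because $\Lambda^a\le A$ is the compensator of $|M-a|$. Partitioning $\{S_i<\infty\}$ into countably many such sets and letting $\eta\to0$ shows that

$$m_i\le\mathbb E[A_{S_{i+1}};S_i<\infty]\le\tfrac12m_i+e_i.$$

The middle term is finite, so $\sum m_i\le2\sum e_i\le2\mathbb E[A_\infty]$. Since

$$M^*\le2A_\infty+\sum_i|M_{S_{i+1}}-M_{S_i}|\mathbb 1_{S_{i+1}<\infty},$$

letting $\varepsilon\to0$ gives (9).

This argument does not use the value of $M_0$. Hence, by Remark 1.4,

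$$\mathbb E\Bigl[\sup_{t\ge T}|M_t-M_T|\Bigm|\mathcal F_T\Bigr]\le4\mathbb E[\Lambda^\sharp|\mathcal F_T]$$

for every stopping time $T$. Applying Lemma 1.3 to the running maximum of $|M|$ yields $\|M^*\|_p\le p\,\|4\Lambda^\sharp+\sup_t|\Delta M_t|\,\|_p$.

Finally, suppose that $D^\sharp\in L^p$. As $2|\Delta M|\le D^\sharp$, stopping when $|M|$ exceeds a constant reduces the claim to the case $M^*\in L^p$. Then

$$[M]_\infty=\int D^a_\infty\,\mathrm da\le2M^*D^\sharp,$$

and the Burkholder–Davis–Gundy and Cauchy–Schwarz inequalities give $\|M^*\|_p^2\le C_p\|M^*\|_p\|D^\sharp\|_p$. □

**Remark 4.3.** If $M$ is continuous then $\Lambda=D=L$, and Theorem 4.2 is the theorem of Barlow and Yor for $p\ge1$; the range $p<1$ is not treated here. There is no lower bound in terms of $L$ alone, since $L$ vanishes for a discrete-time martingale. For such a martingale, (9) states that $\mathbb E[\sup_n|M_n|]$ is equivalent to

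$$\mathbb E\Bigl[\sup_a\sum_{n\ge1}\bigl(\mathbb E[|M_n-a|\mid\mathcal F_{n-1}]-|M_{n-1}-a|\bigr)\Bigr],$$

whatever the filtration.

## 5. Exceptional levels

**Definition 5.1.** A *gauge* is a continuous, increasing function $h:\mathbb R_+\to\mathbb R_+$ which vanishes only at $0$ and is such that $h(r)/r$ is non-increasing. A semimartingale $X$ has *$h$-summable jumps* if

$$\sum_{0<s\le t}|\Delta X_s|\,h(|\Delta X_s|)<\infty\qquad\text{almost surely, }\forall t>0;$$

this is no restriction if $h(r)=r$. An *$h$-set* is a bounded, right-closed set of zero Lebesgue measure whose gaps $G$ satisfy $\sum_Gh(|G|)<\infty$. Let

$$\mathcal E(X):=\{a\in\mathbb R:\mathbb P(L^a_\infty>0)>0\}.$$

**Lemma 5.2.** *Let $h$ be a gauge, let $m$ be a measure on $\mathbb R^2$ such that $\int\rho\,h(\rho\wedge1)\,\mathrm dm<\infty$ and let $K(a):=\int k^a\,\mathrm dm$. Let $\Lambda$ be a càdlàg function on $[\alpha,\beta]$ such that $\Lambda-K$ is non-negative everywhere and zero almost everywhere. If $c>0$ then*

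$$F:=\{a\in[\alpha,\beta[\,:\Lambda(a)-K(a)\ge c\}$$

*is an $h$-set.*

**Proof.** The set $F$ is null, and it is right closed by Fatou's lemma. Dividing $[\alpha,\beta[$ into finitely many pieces, it may be assumed that $\beta-\alpha\le1$ and that the oscillation of $\Lambda$ on $[\alpha,\beta[$ is at most $c/2$.

Let $a_0<\cdots<a_n$ be points of $F$, let $I_i:=[a_{i-1},a_i]$ and let $r_i:=|I_i|$. The functions $K$ and $\Lambda$ have the same average over $I_i$, so

$$\frac c2\le\int\Bigl(k^{I_i}-\frac{k^{a_{i-1}}+k^{a_i}}2\Bigr)\mathrm dm.$$

For fixed $x$ and $y$, the function $a\mapsto k^a(x,y)$ is convex on $]-\infty,x[$ and on $[x,\infty[$. The integrand is therefore non-positive unless $x\in\,]a_{i-1},a_i]$, and in that case it is at most $2\rho\wedge(\rho^2/r_i)$. Considering the cases $r_i\le\rho$ and $r_i>\rho$ separately,

$$h(r_i)\bigl(2\rho\wedge(\rho^2/r_i)\bigr)\le2\rho\,h(\rho\wedge1).$$

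Each $x$ lies in at most one of the intervals $]a_{i-1},a_i]$, so

$$\sum_{i=1}^nh(r_i)\le\frac4c\int\rho\,h(\rho\wedge1)\,\mathrm dm.$$

Since $F$ is right closed, the right endpoint of each gap belongs to $F$. Given finitely many gaps, take $a_1,\dots,a_n$ to be their right endpoints and $a_0$ to be a point of $F$ to the left of them all. The $i$th gap is contained in $I_i$, and the result follows. □

**Theorem 5.3.** *Let $X$ be a purely discontinuous semimartingale with $h$-summable jumps. Then $\mathcal E(X)$ is a countable union of $h$-sets and so, almost surely, is $\{a:L^a_\infty>0\}$.*

**Proof.** Pass to the equivalent measure used in Theorem 3.1, so that $X$ is special. The sum of $|\Delta X_s|h(|\Delta X_s|)$ over the jumps of size at most $1$ is locally integrable. Together with (2), this shows that

$$\kappa_t:=\int\rho\,h(\rho\wedge1)\,\mathrm d\nu_t<\infty$$

almost surely. By the occupation formula, $\Lambda^a_t-K^a_t=L^a_t$ vanishes for almost all $a$. The second claim follows by applying Lemma 5.2 pathwise, with $m=\nu_n$ and $[\alpha,\beta]=[-n,n]$, for every integer $n\ge1$.

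For the first, let $\Omega_{n,j}$ be the event on which $\kappa_n+\sup_{|a|\le n}\Lambda^a_n\le j$. Apply Lemma 5.2 on $[-n,n]$ with

$$m:=\mathbb E[\nu_n;\Omega_{n,j}]\qquad\text{and}\qquad\Lambda(a):=\mathbb E[\Lambda^a_n;\Omega_{n,j}],$$

the latter being càdlàg by dominated convergence. Thus $\{a\in[-n,n[\,:\mathbb E[L^a_n;\Omega_{n,j}]\ge1/j\}$ is an $h$-set, and $\mathcal E(X)$ is the union of these sets over all $n$ and $j$. □

**Remark 5.4.** If $h(r)=r^{p-1}$, where $1<p\le2$, then the $\varepsilon$-neighbourhood of an $h$-set has measure $O(\varepsilon^{2-p})$; compare [5]. Hence both sets in Theorem 5.3 have packing dimension at most $p-1$. If $h(r)=r\log(1/r)$ near $0$ then the closed $h$-sets are those of Beurling and Carleson.

When $X$ has a continuous martingale part, a level should be considered exceptional if its local time is not given by the occupation measure. For $p=1$ the next result is a corollary of Yor's theorem, and for $p=2$ it would be Lebesgue's differentiation theorem.

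**Theorem 5.5.** *Let $1\le p<2$ and let $X$ be a semimartingale such that $\sum_{s\le t}|\Delta X_s|^p<\infty$ almost surely for all $t$. Then, almost surely,*

$$L^a_t=\lim_{\varepsilon\downarrow0}\frac1\varepsilon\int_0^t\mathbb 1_{a\le X_s\le a+\varepsilon}\,\mathrm d[X]^c_s\qquad\forall t\ge0\tag{10}$$

*for all $a$ outside a set of zero $(p-1)$-dimensional Hausdorff measure.*

**Proof.** As before, it may be assumed that $X$ is special, and then $\int\rho\wedge\rho^p\,\mathrm d\nu_n<\infty$ for all $n$. The expression under the limit is $\Lambda^I_t-K^I_t$, where $I=[a,a+\varepsilon]$. As $\varepsilon\downarrow0$, both $\Lambda^I_t\to\Lambda^a_t$ and $k^I\to k^a$.

Always $k^I\le2\rho$. If $|a-x|>2\rho$ then $k^I=0$ unless $\varepsilon\ge|a-x|/2$, so $k^I\le2\rho^2/|a-x|$. In either case $k^I\le6\rho^2/(\rho+|a-x|)$. By dominated convergence, (10) holds for all $t\le n$ whenever

$$P_n(a):=\int\frac{\rho^2}{\rho+|a-x|}\,\mathrm d\nu_n<\infty.$$

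If $p=1$ then $P_n$ is finite everywhere. Otherwise, suppose that the Borel set $\{P_n=\infty\}$ has positive $(p-1)$-dimensional measure. By Frostman's lemma ([12], Theorem 8.8), it carries a probability measure $\sigma$ such that $\sigma([x-r,x+r])\le cr^{p-1}$ for all $x$ and $r$. Then

$$\int\frac{\rho^2}{\rho+|a-x|}\,\sigma(\mathrm da)=\rho^2\int_0^\infty\frac{\sigma([x-r,x+r])}{(\rho+r)^2}\,\mathrm dr\le c'(\rho\wedge\rho^p),$$

so $\int P_n\,\mathrm d\sigma<\infty$, which is a contradiction. □

## 6. Gap diffusions

The converse results are obtained by observing a Brownian motion only when it lies in a closed set. This construction is classical [18]; semimartingale local times of such processes are also computed in [10].

If $M$ is a uniformly integrable martingale such that $M_0=0$ and $M_\infty$ has law $\mu$ then localising (1) shows that

$$\mathbb E[L^a_\infty]+\mathbb E[J^a_\infty]=u_\mu(a):=\int|x-a|\,\mu(\mathrm dx)-|a|.\tag{11}$$

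**Proposition 6.1.** *Let $\mu$ be a centred probability measure on $\mathbb R$ and let $F\subseteq\mathbb R$ be right closed. There exists a uniformly integrable martingale $M$ such that $M_0=0$, $M_\infty$ has law $\mu$ and*

$$\mathbb E[L^a_\infty]=u_\mu(a)\mathbb 1_{a\in F}\qquad\forall a\in\mathbb R.$$

*If $F$ is an $h$-set then $M$ may be taken to be purely discontinuous, with $h$-summable jumps.*

**Proof.** If no gauge is given, take $h(r)=r$. For each component $]\alpha,\beta[$ of $\mathbb R\setminus\overline F$ such that $\alpha\in F$, let $r_j$ be the least solution of

$$h(r_j)=2^{-j}h\bigl((\beta-\alpha)\wedge1\bigr)\qquad(j\ge1).$$

Let $H$ consist of $\overline F$, the origin and all the points $\alpha+r_j$. Then $H$ is closed, and $F$ is exactly the set of limits of strictly decreasing sequences in $H$. If $F$ is an $h$-set then $\sum h(|G|)$, taken over the gaps of $H$, is finite.

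Let $B$ be a Brownian motion started at $0$ and let $T$ be a Skorokhod embedding of $\mu$: a finite stopping time such that $B^T$ is uniformly integrable and $B_T$ has law $\mu$. Let

$$\tau_t:=\inf\{s>t:B_s\in H\}\wedge T,\qquad M_t:=B_{\tau_t},\qquad S:=\inf\{t:\tau_t=T\}.$$

Then $M$ is a uniformly integrable martingale for $(\mathcal F_{\tau_t})_{t\ge0}$, with $M_0=0$. It lies in $H$ on $[0,S[$ and equals $B_T$ on $[S,\infty[$. The two ends of any jump lie in the closure of a single component of $\mathbb R\setminus H$.

If $a\in F$ then $a$ lies neither in such a component nor at its left endpoint. Hence $J^a=0$, and (11) gives $\mathbb E[L^a_\infty]=u_\mu(a)$.

If $a\notin F$, choose $b>a$ such that $]a,b]$ does not meet $H$, and let $f(x):=(x-a)^+-(x-b)^+$. On $[0,S[$ the process $f(M)$ takes only the values $0$ and $b-a$, so it is the sum of its jumps there, and the left derivative $f'(M_-)$ vanishes. By the Meyer–Itô formula, $L^a=L^b$ on $[0,S[$. This is zero because $M$ avoids $b$ before $S$. As $M$ is constant after $S$, it follows that $L^a=0$.

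Now let $F$ be an $h$-set. Then $\mathbb E[[M]^c_\infty]=\int_Fu_\mu(a)\,\mathrm da=0$. Every jump before $S$ crosses a gap $G$ of $H$ from end to end. By Doob's upcrossing inequality, the expected number of such crossings is at most $c/|G|$, where $c$ depends only on $\mu$. Hence

$$\mathbb E\Bigl[\sum_{s<S}|\Delta M_s|\,h(|\Delta M_s|)\Bigr]\le c\sum_Gh(|G|)<\infty.\qquad\square$$

**Theorem 6.2.** *Let $\mu$ be a centred probability measure on $\mathbb R$. A function $\ell$ is of the form $a\mapsto\mathbb E[L^a_\infty]$, for some uniformly integrable martingale with initial value $0$ and terminal law $\mu$, if and only if $\ell$ is right upper semicontinuous and $0\le\ell\le u_\mu$.*

**Proof.** Necessity follows from (11) and Fatou's lemma, since $u_\mu$ is continuous.

Conversely, the set $F_\theta:=\{a:\ell(a)\ge\theta u_\mu(a)\}$ is right closed for all $\theta\in[0,1]$. Let $\theta$ be uniformly distributed, independent of $B$ and known at time $0$, and perform the previous construction with $F_\theta$. (This is measurable in $\theta$, since $\theta\mapsto F_\theta$ is monotone and $\ell$ is Borel.) Then

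$$\mathbb E[L^a_\infty]=u_\mu(a)\,\mathbb P(a\in F_\theta)=\ell(a).\qquad\square$$

**Theorem 6.3.** *Let $h$ be a gauge. Every countable union of $h$-sets equals $\mathcal E(M)$ for some purely discontinuous, square-integrable martingale $M$ with $h$-summable jumps.*

**Proof.** Let the sets be $(F_n)_{n\ge1}$ and let $\mu$ be the standard normal law, so that $u_\mu>0$ everywhere. Choose $n$ at time $0$ with probability $2^{-n}$, independently of $B$, and apply Proposition 6.1 to $F_n$. Then

$$\mathbb E[L^a_\infty]=u_\mu(a)\sum_n2^{-n}\mathbb 1_{a\in F_n}.\qquad\square$$

**Remark 6.4.** A single point is an $h$-set for every gauge. Hence, however slowly $h$ tends to $0$, there is a martingale with $h$-summable jumps whose local times have no right-continuous version; in this sense Hypothesis A is optimal. A self-similar Cantor set of dimension less than $p-1$ is an $h$-set for $h(r)=r^{p-1}$, so the exponent $p-1$ cannot be lowered in Remark 5.4 or Theorem 5.5.

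## 7. The monotone Poisson process

Let $Y_t:=X_t+t$, where $X$ is the normal martingale such that $X_0=0$ and

$$\mathrm d[X]_t=(1-t-X_{t-})\,\mathrm dX_t+\mathrm dt.$$

The following facts are taken from [4]. The process $Y$ is purely discontinuous and all its jumps end at $1$. The set $\{t:Y_t=1\}$ has zero Lebesgue measure, and $Y$ is strictly monotone on each excursion interval after its first jump. For each $a\ne1$ the local time $L^a$ vanishes, whereas $L^1$ does not.

**Proposition 7.1.** *Almost surely, $L^a\equiv0$ for all $a\ne1$ simultaneously and, uniformly for $t$ in bounded intervals,*

$$L^1_t=\lim_{\varepsilon\downarrow0}2\varepsilon\int_0^t\frac{\mathbb 1_{Y_s>1+\varepsilon}}{(Y_s-1)^2}\,\mathrm ds=\lim_{\varepsilon\downarrow0}2\varepsilon\int_0^t\frac{\mathbb 1_{Y_s\le1-\varepsilon}}{(Y_s-1)^2}\,\mathrm ds.$$

**Proof.** Every level other than $0$ and $1$ is visited only countably often, so the first claim follows from Theorem 3.1(i) and the fact that $L^0=0$.

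Since $\langle X\rangle_t=t$, jumps from $x\ne1$ occur at the rate $(x-1)^{-2}$. The two expressions under the limits are therefore $K^{1+\varepsilon}_t$ and $K^{1-\varepsilon}_t$, which equal $\Lambda^{1+\varepsilon}_t$ and $\Lambda^{1-\varepsilon}_t$. As $k^1(x,1)=0$, also $\Lambda^1=L^1$. Finally, $V_t=t$ and $Y$ spends no time at $1$, so $\Lambda$ is continuous at this level, by (3) and Theorem 2.3. □

Thus the isolated local time found in [4] is the value at $1$ of a function which is continuous there, and which is supplied at every other level by the jumps.

## Appendix A. The modulus of continuity

The following bound is attained by Brownian motion [16], so no local martingale has a rougher predictable local time.

**Theorem A.1.** *Let $M$ be a local martingale, let $I_0$ be a compact interval and let $t\ge0$. Almost surely,*

$$\limsup_{r\downarrow0}\ \sup_{a,b\in I_0,\ |a-b|\le r}\frac{|\Lambda^a_t-\Lambda^b_t|}{\sqrt{r\log(1/r)}}\le\Bigl(8\sup_{a\in I_0}\Lambda^a_t\Bigr)^{1/2}.$$

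**Proof.** Fix rational numbers $\eta\in\,]0,1[$ and $w>0$, and work on the event where $\sup_{a\in I_0}\Lambda^a_t\le w$. Let

$$r_n:=(1+\eta)^{-n},\qquad v_n:=(1+\eta)\log(1/r_n),\qquad\theta_n:=\sqrt{v_n/(2wr_n)}.$$

Let $a,b\in I_0\cap\eta r_n\mathbb Z$ be such that $|a-b|\le r_n$, and let $N$ be the martingale part of $(\psi^a-\psi^b)(M)$. Then $|\Lambda^a_t-\Lambda^b_t|\le2r_n+|N_t|$ and $|\Delta N|\le4r_n$, and $\langle N\rangle_t\le4wr_n$ by Lemma 2.2.

There are $O(1/r_n)$ such pairs, and $\theta_nr_n\to0$. By Lemma 1.1 and the Borel–Cantelli lemma, for all large $n$ each of them satisfies

$$|\Lambda^a_t-\Lambda^b_t|\le(1+o(1))(2wr_n\theta_n+v_n/\theta_n)=(1+o(1))\sqrt{8wr_nv_n}.$$

Suppose that $r_{n+1}<r\le r_n$ and $|a-b|\le r$. Either $|a-b|\le\eta r_n$, or $a$ and $b$ may be moved towards each other, by at most $\eta r_n$, onto the grid. By (4), the resulting error is at most $c\sqrt{\eta r\log(1/r)}$ for all small $r$, where the random constant $c$ does not depend on $\eta$. Letting $\eta\to0$ gives the bound $\sqrt{8w}$, as required. □

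## Appendix B. An invariance principle

**Theorem B.1.** *Let $(M^n)_{n\ge1}$ be local martingales, null at $0$, which converge in law to a continuous local martingale $M$. Suppose that $\mathbb E[\sup_{s\le t}|\Delta M^n_s|]\to0$ for all $t$. Then $(M^n,\Lambda(M^n))$ converges in law to $(M,L(M))$, as a càdlàg process with values in $\mathbb R\times C(\mathbb R)$, where $C(\mathbb R)$ has the topology of locally uniform convergence.*

**Proof.** For a bounded interval $I$, let

$$A^n:=L^I(M^n)+J^I(M^n)=\psi^I(M^n)-\psi^I(0)-\int(\psi^I)'(M^n_{s-})\,\mathrm dM^n_s.$$

The hypothesis on the jumps ensures that stochastic integrals of continuous functions of $M^n$ converge in law, jointly with $M^n$ ([8], Theorem VI.6.22 and Corollary VI.6.30). Hence $A^n$ converges in law to $L^I(M)$, jointly with $M^n$ and for any finite collection of intervals.

Fix $t$, $c$ and $\eta>0$, let $\zeta_n:=\sup_{s\le t}|\Delta M^n_s|$, and stop $A^n$ at $t$ or when it first exceeds $c$. The sum of its jumps larger than $\eta$ has mean at most $\mathbb E[c+2\zeta_n;2\zeta_n>\eta]$, which tends to $0$, and the same is true of the compensator of this sum. By Lemma 1.2, the martingale part of the remainder has variance at most $\eta(c+\eta)$. As $(A^n_t)_{n\ge1}$ is tight, it follows that $A^n-\Lambda^I(M^n)\to0$ in probability, uniformly on $[0,t]$.

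The averages $\Lambda^I(M^n)$ therefore converge jointly in law to the averages $L^I(M)$. In particular, the random variables $R_t$ of Theorem 2.3 form a tight sequence. By (8), $\Lambda(M^n)$ is approximated in probability on $I_0\times[0,t]$ by its averages over $\mathcal D_j$ as $j\to\infty$, uniformly in $n$. The same holds for $L(M)$, and the result follows. □
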